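# Near-quadratic query lower bounds for matching size at quasi-polynomial accuracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that estimating the maximum matching size within εn requires n^{2−δ} queries already for ε = δ^{O(log(1/δ))}. The previous bound, due to Azarmehr, Behnezhad, Roghani and Rubinstein, needed ε = δ^{Θ(1/δ²)}. Our bound holds even when adjacency-matrix and adjacency-list queries are both available, and δ may tend to 0 with n. The same improvement follows for earth mover's distance.

## 1. Introduction

Let G be a bipartite graph with n vertices on each side, and let μ(G) be its maximum matching size. A *pair query* asks whether two vertices are adjacent. A *list query* asks for the degree or the i-th neighbour of a vertex. Logarithms are in base 2.

### Previous results

Bhattacharya, Kiss and Saranurak [BKS23] estimate μ(G) within εn using $n^{2-\Omega_\varepsilon(1)}$ pair queries, and ask for the optimal trade-off between accuracy and time. Beretta and Rubinstein [BR24] prove the analogous upper bound for earth mover's distance (EMD).

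Behnezhad, Roghani and Rubinstein [BRR24] proved that for every fixed δ > 0 there is an ε > 0 for which $\Omega(n^{2-\delta})$ list queries are necessary. Azarmehr, Behnezhad, Roghani and Rubinstein [ABRR25] proved the same for pair queries, and hence for EMD. Both constructions nest 4/δ levels with $(10/\delta)^{4/\delta+1}$ layers each. The accuracy in [ABRR25] is
$$\varepsilon=(\delta/10)^{300/\delta^2}.$$
In terms of ε, this gives the exponent $2-(\log(1/\varepsilon))^{-1/2+o(1)}$. To my knowledge, no better dependence was known in either model. The tight bound $\Delta^{\Theta(1/\varepsilon)}$ for small maximum degree Δ [BRR23, CR26] does not cover the near-quadratic range.

### New results

**Theorem 1.** There is an absolute constant δ₀ > 0 with the following property. Let 0 < δ ≤ δ₀, let $n\ge 2^{1/\delta^5}$, and put
$$\varepsilon=\delta^{4\log(1/\delta)}.$$
Every randomized algorithm that estimates μ(G) within εn, with probability at least 2/3 on every input, makes more than $n^{2-\delta}$ queries in the worst case. This holds even if it may use both pair queries and list queries.

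Equivalently, for small fixed ε and large n, the number of queries must exceed
$$n^{\,2-2^{-\frac12\sqrt{\log(1/\varepsilon)}}}.$$
The distance of the exponent from 2 is thus exponentially smaller than before. Taking δ = (log n)^{−1/5} shows that error $n\,2^{-\frac4{25}(\log\log n)^2}$ requires $n^2/2^{(\log n)^{4/5}}$ queries.

**Corollary 2.** For the same δ, n and ε, estimating within ε/2 the EMD between two uniform distributions on n points requires more than $n^{2-\delta}$ distance queries. This holds even for metrics whose nonzero distances are 1/2 and 1.

*Proof.* We use the reduction of [ABRR25]. Give adjacent vertices distance 1/2 and all other distinct vertices distance 1. The EMD between the uniform distributions on the two sides is 1 − μ(G)/(2n). ∎

Theorem 1 does not settle the trade-off. Section 6 limits the room that remains: improving ε to a large constant times δ would require ordered Ruzsa–Szemerédi graphs far denser than any known.

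### Approach

We define an operation that wraps an arbitrary block model inside a larger one. Roughly, an algorithm that explores a κ fraction of the wrapped model can be simulated by one that explores a $\kappa^{3/2}$ fraction of the original. So O(log(1/δ)) levels suffice. The earlier analyses gain only a factor of about $n^\delta$ per level.

Several ingredients come from earlier work:

- the layered chain with "delusive" vertices, here called mixers [BRR23];
- nesting such chains [BRR24];
- label-independent "pseudo edges", here called hits [ABRR25];
- padding adjacency lists with dummy vertices [PR07].

The main new ingredient is the black-box simulation, Proposition 4. Its lazy sampling is in the spirit of coupling from the past [PW96] and information percolation [LS16].

We use the following standard Chernoff bound. If X is binomial and t ≥ 6·E X, then
$$\Pr[X\ge t]\le 2^{-t}.\tag{1}$$

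## 2. Kernels and an exploration game

A *kernel* is a function W: Ω×Ω → [0,1], where (Ω, π) is a finite probability space of *types*. The first argument is the type of a left vertex and the second that of a right vertex.

Let ν(W) be the largest total mass of a nonnegative matrix supported on {W > 0} whose row and column sums are bounded by π. A *cover* is a pair X, Y ⊆ Ω such that W(x,y) > 0 implies x ∈ X or y ∈ Y. By max-flow min-cut, ν(W) is the minimum of π(X) + π(Y) over all covers.

Fix ρ ∈ (0,1). In the *exploration game* for W, a player creates vertices. Each vertex has a known side and a hidden type, drawn independently from π. A *test* of a left vertex of type x and a right vertex of type y is a fresh random bit with mean W(x,y). The player adaptively makes three kinds of move.

- **Root.** Create a vertex on a chosen side.
- **Grow(u).** Create a *child* of u on the opposite side, and see a test of u and the child.
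- **Probe(u,v).** Here u and v are existing vertices on opposite sides, and each pair may be probed once. Independently with probability ρ the probe is a *hit*, and the player sees a test of u and v. Otherwise the player sees "miss".

Finally the player accepts or rejects. Parent–child pairs form a rooted forest.

A player has *budget* (m,D) if it creates at most m vertices and gives each at most D children. The numbers m and D need not be integers. Let Adv(W,W′; m,D) be the largest difference between the acceptance probabilities under W and W′ of a possibly randomized player with this budget. It is zero if m < 1.

## 3. Wrapping a kernel

The parameters are an integer r ≥ 2 and reals 0 < ζ ≤ 1/(10r) and 0 < p ≤ 1/2. Put
$$\alpha=\frac{1-r\zeta}{2r+1},\qquad \lambda=\frac\zeta2,\qquad \gamma=\frac\zeta8,\qquad \eta=\frac{p\zeta^3}{128}.$$
Note that α ≥ 1/(3r) ≥ ζ.

The set S of *states* consists of *layers* 0, 1, …, 2r and *mixers* z₁, …, z_r. The distribution σ on S gives mass α to each layer and ζ to each mixer.

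Layer i has *depth* min(i, 2r+1−i), and z_k has depth k. Let S_k be the set of states of depth k. Thus S₀ = {0}, and S_k = {k, 2r+1−k, z_k} for 1 ≤ k ≤ r. Let Z_k be the set of states of depth at least k, which is empty for k > r.

For distinct states, write s ∼ t if, for some k, one of them is z_k and the other lies in Z_k. Write s → t for the arcs of the directed cycle
$$0\to1\to\cdots\to r\to z_r\to r+1\to\cdots\to 2r\to0 .$$
For s ≠ t define
$$K_0(s,t)=\frac\zeta8\,\mathbf 1[s\sim t]+\frac{\eta}{\sigma(s)\sigma(t)}\,\mathbf 1[s\to t].$$
Set K₀(0,0) = 0. For s ≠ 0, choose K₀(s,s) so that $\sum_t\sigma(t)K_0(s,t)=\lambda$. The off-diagonal terms contribute at most ζ/8 + η/ζ ≤ ζ/4, so K₀(s,s) ≥ ζ/4.

Next define
$$K_1(s,t)=K_0(s,t)+\frac{\zeta^3}{16}\cdot\frac{(\mathbf 1[s=r]-\mathbf 1[s=z_r])(\mathbf 1[t=r+1]-\mathbf 1[t=z_r])}{\sigma(s)\sigma(t)} .$$
The matrices K₀ and K₁ agree outside S_r×S_r and have the same σ-weighted row and column sums. Only the entries (r, z_r) and (z_r, r+1) decrease, each by at most ζ/16.

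If K is K₀, K₁ or the transpose of either, then the following hold.

- **(K1)** $\sum_t\sigma(t)K(s,t)=\lambda$ for every s ≠ 0, and 0 ≤ K ≤ 1/2.
- **(K2)** K(s, z_k) ≥ ζ/16 for all s ∈ Z_k and 1 ≤ k ≤ r.
- **(K3)** For t ∈ S_k, the quantity σ(t)K(s,t) is constant over s ∈ Z_{k+2}, and varies by at most η/ζ over s ∈ Z_{k+1}.

For (K1), the weighted row and column sums at each state agree, because ∼ is symmetric and each state on the cycle has one incoming and one outgoing arc. Every entry is therefore at most λ/ζ = 1/2. Property (K2) is immediate. For (K3), if s is deeper than t, then s ∼ t holds exactly when t is a mixer. Also, an arc changes depth by at most one.

The *wrapping* of W is the kernel on (S×Ω, σ×π) given by
$$\widehat W((s,y),(t,y'))=(1-pW(y,y'))\,K_0(s,t)+pW(y,y')\,K_1(s,t).$$

**Lemma 3.** We have
$$\alpha(2r+\nu(W))\le\nu(\widehat W)\le\alpha(2r+\nu(W))+2r\zeta .$$
If all positive entries of W are at least ω ∈ (0,1], then all positive entries of Ŵ are at least pζ³ω/256.

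*Proof.* View Ŵ as a block matrix indexed by states, and take layer indices modulo 2r+1. Among blocks between layers, block (r, r+1) has the same support as W. The other blocks (i, i+1), and the blocks (i,i) with i ≠ 0, are entirely positive. All remaining blocks between layers vanish.

For the lower bound, let f be an optimal matrix for W, of mass ν. Place αf in block (r, r+1), and place αν·(π×π) in every other block (i, i+1). Each layer i ≠ 0 now has unused capacity α(1−ν) on both sides, which we match inside block (i,i). The total is (2r+1)αν + 2rα(1−ν) = α(2r+ν).

For the upper bound, form a cover from the mixers on both sides, the right layers 1, …, r, the left layers r+1, …, 2r, and an optimal cover of W in block (r, r+1).

Finally, where K₀ > 0 we have K₀ ≥ η, so Ŵ ≥ η/2. The other positive entries lie in block (r, r+1) and are at least pωζ³/16. ∎

## 4. The simulation

**Proposition 4.** Let D ≥ 20⁴, $p=D^{-3/4}/20$ and κ = ρm. Suppose that
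$$D^{-(r-1)/2}\le\kappa\le D^{-1},\qquad D^{-1/6}\le\zeta\le \frac1{10r}.$$
Then for all kernels W and W′,
$$\mathrm{Adv}(\widehat W,\widehat {W'};m,D)\le \mathrm{Adv}(W,W';m\sqrt\kappa,D^{1/4})+100D^{-1/8}+4m\,2^{-D^{1/4}/3}.$$

We will implement the game for Ŵ so that few vertices ever need their Ω-type. Only those vertices will be created in the game for W.

### 4.1 Sampling a child in stages

Suppose a parent has state s, and let β ∈ {0,1}. Let K be K_β if the parent is on the left, and its transpose otherwise. We want to sample a child state t with law σ, together with a bit c of mean K(s,t).

We sample c first. By (K1), its law depends only on the parent's side and on whether s = 0. We then sample t in *stages* k = 0, 1, …, r. Stage k is reached when t is known to lie in Z_k. It outputs either the value of t, if t ∈ S_k, or "deeper".

Let q_s be the correct conditional law of this output, with k, c, β and the side suppressed from the notation. For k < r it does not depend on β, since K₀ and K₁ have the same weighted sums and agree outside S_r×S_r.

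Each stage k ≥ 1 has independent *coins*: bits A_k and B_k with means γ and p, and a uniform U_k ∈ [0,1]. Stage 0 has a uniform U₀, and we set A₀ = 0 and B₀ = 1.

**Lemma 5.** The output of stage k can be generated from s, c, the side, the coins of stage k and, if k = r, the bit β, so that the following hold when all arguments other than s are fixed.

1. If A_k = 1, the output is z_k for every s ∈ Z_k.
2. If B_k = 0, the output is the same for all s ∈ Z_{k+1}.
3. The output is always the same for all s ∈ Z_{k+2}.

*Proof.* We sample from any distribution by inverse transform using U_k, so equal distributions give equal outputs. By (K1) and (K3), q_s is constant over s ∈ Z_{k+2}. If k = 0 or s ∉ Z_k, we sample directly from q_s.

Now let k ≥ 1 and s ∈ Z_k. By (K1) and (K2),
$$\Pr[t=z_k\mid c=1]\ge\frac{\zeta\cdot\zeta/16}{\lambda}=\gamma,\qquad \Pr[t=z_k\mid c=0]\ge\frac\zeta2\ge\gamma .$$
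Hence $q_s=\gamma\,\mathbf 1_{z_k}+(1-\gamma)q'_s$ for some distribution q′_s. If A_k = 1, output z_k. If A_k = 0 and s ∈ S_k, sample from q′_s.

It remains to treat A_k = 0 and s ∈ Z_{k+1}. By (K1) and (K3), Pr[t ∈ Z_k | c] is the same for all these s, and it is at least γ. So for each of the three states t ∈ S_k, the value q_s(t) varies over these s by at most η/(ζλγ) = p/8. The probability of "deeper" varies by at most 3p/8. Summing over the four outputs o gives
$$\sum_o\min_{s\in Z_{k+1}}q'_s(o)\ge1-\frac{6p/8}{1-\gamma}\ge1-p .$$
Therefore $q'_s=(1-p)q^*+p\,q''_s$ for distributions $q^*$ and $q''_s$, where $q^*$ does not depend on s. Sample from $q^*$ if B_k = 0, and from $q''_s$ otherwise. Since $q''_s$ is constant over Z_{k+2}, all three properties hold. ∎

### 4.2 A lazy implementation

Fix a player P with budget (m,D). By averaging, we may assume that P is deterministic. We implement its game for Ŵ as follows.

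Each vertex v has type (s_v, y_v), where the y_v are independent with law π.

- For a root v, draw s_v from σ.
- For a child v of u, draw an independent bit h_v of mean p, and a W-test ξ_v of u and v using the types y_u, y_v. Generate (c_v, s_v) as in Section 4.1, from s_u and β = h_vξ_v, with fresh coins. Show c_v to P.
- At a hit between a left vertex u and a right vertex v, draw a fresh bit h of mean p and a fresh W-test ξ. Show P a bit of mean $K_{h\xi}(s_u,s_v)$.

The definition of Ŵ shows that this is exactly the game for Ŵ.

A *reader* computes the answers to P while inspecting only some of these random variables. It uses three procedures.

**Open(v).** If v is already open, do nothing. Otherwise declare v *open*, and if v has a parent, read h_v. If h_v = 1, also read ξ_v and call Open on the parent.

**Reveal(v,k).** If v is a root, read s_v. Otherwise run, in increasing order, those stages j < k at v that have not yet been run, stopping once s_v is known. Afterwards the reader either knows s_v or knows that s_v ∈ Z_k.

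**Running stage j at a vertex v with parent u.** Read the coins of this stage. Then call

- Reveal(u, j) if A_j = 1;
- Reveal(u, j+1) if A_j = 0 and B_j = 0;
- Reveal(u, j+2) otherwise.

If j = r, also call Open(v), which determines β. By Lemma 5, the reader can now compute the output of the stage.

The recursion moves towards the root, so it terminates.

To answer Grow(u), the reader calls Reveal(u,1) and computes the new bit c. At a hit (u,v), it opens u and v, reads the h and ξ of the hit, calls Reveal(u, r+1) and Reveal(v, r+1), and computes the answer.

The reader's *history* is everything it has read. The history determines the moves of P and the next variable to be read. The stage coins, the bits h_v and the hit indicators are independent of each other and of all the other underlying randomness. This gives the following fact.

> **(F)** Conditional on the history at any time, the unread stage coins, unread bits h_v and future hit indicators are independent and have their original laws.

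**Lemma 6.** The final set O of open vertices satisfies E|O| ≤ 64mκ/ζ.

*Proof.* At most m²/2 pairs are probed, so the expected number of endpoints of hits is at most ρm² = mκ.

Let R_k be the expected number of vertices at which stage k is run. Suppose stage k ≥ 2 is run at u, so that s_u ∈ Z_k. We claim that one of the following holds:

- u is an endpoint of a hit;
- some child of u runs stage k−1 with B_{k−1} = 1;
- some child of u runs stage k with A_k = 0.

Indeed, unless it is caused directly by a hit, the run is caused by a stage j ≥ k−1 at a child. The cases j = k−1 and j = k give the last two alternatives. If j > k, then stage k at that child returned "deeper". Since s_u ∈ Z_k, Lemma 5(1) shows that the child has A_k = 0.

Each child has only one parent, and the coins of a stage are unread when the stage starts. So (F) gives
$$R_k\le m\kappa+pR_{k-1}+(1-\gamma)R_k ,$$
that is, R_k ≤ (p/γ)R_{k−1} + mκ/γ. The hypotheses give $p/\gamma\le D^{-1/2}\le1/2$. Since R₁ ≤ m,
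$$R_r\le mD^{-(r-1)/2}+2m\kappa/\gamma\le m\kappa(1+2/\gamma).$$

A vertex is opened by its own stage r, by a hit, or by a newly opened child v with h_v = 1. By (F) again,
$$\mathbb E|O|\le R_r+m\kappa+p\,\mathbb E|O|.$$
Hence E|O| ≤ 8mκ/γ = 64mκ/ζ. ∎

### 4.3 Three unlikely events

Call the forest edge from v to its parent *live* if h_v = 1, whether or not this bit has been read. A *cluster* is a connected component of the live edges, possibly a single vertex. Clusters grow by gaining leaves and never merge.

A cluster and its vertices are *active* if the cluster contains an open vertex. By the definition of Open, the top vertex of an active cluster is open.

Put $D'=D^{1/4}$ and consider the following events.

- E₁: more than m√κ vertices are eventually active.
- E₂: some hit joins two vertices that, just before the probe, lie in the same inactive cluster.
- E₃: some vertex is incident to more than D′ live edges and hits in total.

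**Lemma 7.** $\Pr[E_1\cup E_2\cup E_3]\le 50D^{-1/8}+2m\,2^{-D'/3}$.

*Proof.* **Event E₁.** Condition on the final history. Let ℓ(v) be the distance from v to its nearest open ancestor, counting v itself, with ℓ(v) = ∞ if there is none. If v is active, then the ℓ(v) edges above it are live. Their bits are unread, so by (F) this has probability $p^{\ell(v)}$.

The number of vertices with ℓ(v) = ℓ is at most
$$\min(m,|O|D^\ell)\le m^{1/4}|O|^{3/4}D^{3\ell/4}.$$
Since $pD^{3/4}=1/20$, the conditional expected number of active vertices is at most $2m^{1/4}|O|^{3/4}$. By Jensen's inequality and Lemma 6, the unconditional expectation is at most $2m(64\kappa/\zeta)^{3/4}$. Markov's inequality gives
$$\Pr[E_1]\le46\,\kappa^{1/4}\zeta^{-3/4}\le46D^{-1/8}.$$

**Event E₂.** Condition on the history just before a probe (u,v). For u and v to share an inactive cluster, they must be joined by a forest path that has no open vertex and whose edges are all live. By (F), this probe causes E₂ with probability at most $\rho\,p^{\mathrm{dist}(u,v)}$.

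Distances between existing vertices never change. Every forest path can be traversed from one of its ends by going up i steps and then down j ≤ i steps. So in every possible final forest,
$$\sum_{\{u,v\}}p^{\mathrm{dist}(u,v)}\le m\sum_{j\ge0}\sum_{i\ge j}p^{i+j}D^j=\frac{m}{(1-p)(1-p^2D)}\le2m .$$
Hence Pr[E₂] ≤ 2κ ≤ 2/D.

**Event E₃.** The number of live edges from a vertex to its children is dominated by a binomial of mean at most pD = D′/20. The number of hits at a vertex is dominated by a binomial of mean at most κ ≤ 1. By (1), except with probability $2m\,2^{-D'/3}$, both counts are below D′/3 at every vertex. The parent edge adds at most one. ∎

### 4.4 Proof of Proposition 4

We build a player P′ for the game for W. It runs P and the reader. It generates the root states, the coins and all the bits h itself, so it knows the clusters. It passes a variable to the reader only when the reader asks for it.

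P′ maintains the following invariant. Every active vertex v has a *copy* on the same side in the game for W, whose hidden type serves as y_v. Moreover, P′ has obtained the test ξ of every live edge in an active cluster.

Given a copy of v, to *copy the cluster from v* means to traverse that cluster starting at v, making one Grow move for each edge. This creates the other copies and supplies the tests. The traversal need not follow the orientation of the original forest.

P′ acts as follows.

1. When an active vertex receives a child along a live edge, P′ makes the corresponding Grow move.
2. When stage r opens a vertex of an inactive cluster, P′ creates a root as its copy and copies the cluster from it.
3. When P probes two active vertices, P′ probes their copies. This determines whether there is a hit and, if so, its test ξ.
4. When P probes (u,v) and one endpoint, say v, is inactive, P′ itself draws the hit indicator. On a miss it makes no move. On a hit it halts if u and v share a cluster. Otherwise it proceeds in three steps:
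   - If u is inactive, it creates a root as the copy of u and copies that cluster.
   - It creates the copy of v by a Grow move from the copy of u, and uses the resulting test as the ξ of the hit.
   - It copies the cluster of v from v.

P′ also halts if its next move would exceed the budget (m√κ, D′). It rejects if it halts early, and otherwise returns the output of P. Its description does not depend on W.

Until a cluster becomes active, neither its types y nor its tests ξ have been used. We may therefore draw them at the moment of activation. They are independent types with conditionally independent tests, so their joint law is the same for every order of traversal. This is exactly the law that the Root and Grow moves supply. In cases 3 and 4, a hit has probability ρ and carries a fresh test, as required.

The simulation can thus be coupled with the experiment of Section 4.2 so that they agree until P′ halts early. An early halt implies E₁, E₂ or E₃. So the acceptance probabilities of P under Ŵ and of P′ under W differ by at most the bound in Lemma 7. Applying this to both W and W′ proves the proposition. ∎

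## 5. Proof of Theorem 1

Throughout, δ is sufficiently small. The notation o(1) refers to δ → 0, uniformly over $n\ge2^{1/\delta^5}$.

### 5.1 The two kernels

Set
$$b=\lceil\varepsilon^{-2}\rceil,\qquad \zeta=\frac1b,\qquad N=b\Big\lfloor \frac n{b+1}\Big\rfloor,$$
$$D=n^{\delta/4},\qquad\rho=\frac D{20N},\qquad L=\Big\lceil\log_{3/2}\frac4\delta\Big\rceil .$$
Then N ≥ n/2 and N + N/b ≤ n. For 0 ≤ j ≤ L, set
$$D_j=D^{4^{-j}},\qquad \kappa_j=D^{-(3/2)^j}=D_j^{-6^j},\qquad m_j=\kappa_j/\rho,$$
$$r_j=2\cdot6^j+1,\qquad p_j=D_j^{-3/4}/20 .$$

Since $4^L=O(\delta^{-3.42})$,
$$\log D_L\ge\delta^{4.5}\log n\ge(\log n)^{1/10}\ge\delta^{-1/2}.$$
On the other hand, L·log(1/ζ) = O(log³(1/δ)). So for any fixed C and small enough δ,
$$D_L\ge\zeta^{-CL}\qquad\text{and}\qquad D_L\ge(\log n)^C.\tag{2}$$
Also $r_j\le\delta^{-O(1)}$, so ζ ≤ 1/(10r_j) for every j.

Let $W_L^0\equiv0$ and $W_L^1\equiv1$ be kernels on a one-point space. For j = L−1, …, 0 and i ∈ {0,1}, let $W_j^i$ be the wrapping of $W_{j+1}^i$ with parameters r_j, ζ, p_j. Write $W^i=W_0^i$.

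At each level, the hypotheses of Proposition 4 hold for the budget (m_j, D_j). Moreover $m_j\sqrt{\kappa_j}=m_{j+1}$ and $D_j^{1/4}=D_{j+1}$. Since κ_L ≤ 1/n, we have m_L < 1, so the advantage at level L is zero. All m_j are at most n. Using (2), we obtain
$$\mathrm{Adv}(W^0,W^1;m_0,D)\le L\big(100D_L^{-1/2}+4n\,2^{-D_L/3}\big)=o(1).\tag{3}$$

Lemma 3 and the bound 3r_j ≤ 9·6^j give
$$\nu(W^1)-\nu(W^0)\ge9^{-L}\,6^{-L(L-1)/2}-2\zeta\sum_{j<L}r_j .$$
Because (log 6)/(2 log²(3/2)) < 3.78, the first term is at least $2^{-3.8\log^2(1/\delta)}=\varepsilon^{0.95}$. The subtracted term is at most $\varepsilon^2\delta^{-O(1)}$. Hence
$$\nu(W^1)-\nu(W^0)\ge10\varepsilon .\tag{4}$$

### 5.2 The random graphs

Let $G^i$ have N vertices on each side, with independent types from the type space (Ω, π) of $W^i$. Each left–right pair is independently a hit with probability ρ. A hit is an edge if its $W^i$-test equals 1.

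**Lemma 8.** With probability 1 − o(1), $|\mu(G^i)-\nu(W^i)N|\le4\zeta N$.

*Proof.* We have $|\Omega|=\prod_{j<L}(3r_j+1)\le\zeta^{-L}$. On either side, let N_x count the vertices of type x. By Cauchy–Schwarz and (2),
$$\mathbb E\sum_x|N_x-\pi(x)N|\le\sqrt{|\Omega|N}=o(\zeta N).$$
So with probability 1 − o(1) this sum is at most ζN on both sides. An optimal cover of $W^i$ then gives a vertex cover of size at most $(\nu(W^i)+2\zeta)N$. This proves the upper bound.

Since $p_j=D_{j+1}/(20D_j)$, Lemma 3 shows that all positive entries of $W^i$ are at least
$$\omega=(D_L/D)(\zeta^3/5120)^L.$$
By (2), $\rho\omega N\ge3\zeta^{-2L-2}$.

Condition on the types. Consider a left set of vertices of one type x and a right set of one type y, where $W^i(x,y)>0$ and both sets have size at least $\zeta^{L+1}N$. The probability that no edge joins them is at most $e^{-3N}$. There are at most $4^N$ pairs of sets, so with probability 1 − o(1) every such pair is joined by an edge.

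Now take any vertex cover of $G^i$. On each side, select the types that have fewer than $\zeta^{L+1}N$ vertices outside it. The selected types form a cover of $W^i$. The vertex cover therefore has size at least
$$\nu(W^i)N-2\zeta N-2|\Omega|\zeta^{L+1}N\ge(\nu(W^i)-4\zeta)N .$$
König's theorem finishes the proof. ∎

**Lemma 9.** An algorithm making at most $Q=b^2n^{2-\delta}$ pair queries distinguishes G⁰ from G¹ with advantage o(1).

*Proof.* We may assume that it queries only left–right pairs and never repeats a query. We simulate it in the exploration game, creating a copy of a vertex when that vertex first lies in a queried hit.

If both endpoints of a query have copies, probe them. Otherwise draw the hit indicator privately. On a hit, create a root for one endpoint if neither has a copy, and create the remaining copy by a Grow move, which supplies the test. Misses are independent of the types, so this simulation is exact.

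The expected number of copies is at most 2ρQ. The probability that it exceeds m₀ = 1/(ρD) is at most
$$2\rho^2DQ\le b^2/D=o(1).$$
By (1), the probability that some vertex lies in more than D hits is at most $2N\,2^{-D}=o(1)$. Halting when the budget (m₀, D) would be exceeded and applying (3) proves the lemma. ∎

### 5.3 Adding list queries

We transform $G=G^i$ into a graph $G^*$ whose degrees do not depend on G.

Split each side into N/b fixed groups of size b. Add a left vertex a_I for every left group I, and a right vertex a_J for every right group J. For each pair (I,J), do the following.

- Insert the edges u a_J for all u ∈ I, and a_I v for all v ∈ J, at fixed positions in the adjacency lists.
- If G has exactly one edge uv between I and J, replace u a_J and a_I v by uv and a_I a_J. At each of the four endpoints, the new edge takes the list position of the removed one.

These are the only edges of $G^*$. Add isolated vertices so that each side has n vertices.

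All degrees in $G^*$ are fixed. Each adjacency-matrix entry and each list entry depends on at most one block I×J of G. So any query to $G^*$ can be answered with at most b² pair queries to G.

The added vertices increase the matching size by at most 2ζN. An edge of G is absent from $G^*$ only if its block contains a second edge. The expected number of such edges is at most N²b²ρ² ≤ b²D² = o(ζN). Together with Lemma 8, this shows that with probability 1 − o(1),
$$|\mu(G^*)-\nu(W^i)N|\le6\zeta N .$$

By (4), the two resulting intervals are separated by at least (10ε − 12ζ)N > 2εn. An algorithm that estimates $\mu(G^*)$ within εn with probability 2/3 therefore distinguishes G⁰ from G¹ with advantage at least 1/3 − o(1). By Lemma 9, it must make more than $n^{2-\delta}$ queries. This proves Theorem 1. ∎

## 6. How much room remains

Let T = T(n,ε) be the largest length of a sequence of matchings M₁, M₂, … in K_{n,n}, each of size ⌈εn⌉, such that for i < j no edge of M_j has both endpoints in V(M_i). This is the bipartite *ordered Ruzsa–Szemerédi* number of Behnezhad and Ghafari [BG24]. For small fixed ε, the best known constructions give $T\ge n^{\Omega(1/\log\log n)}$ [FLN+02], and it is open whether $T=n^{o(1)}$.

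**Proposition 10.** There are absolute constants c, C > 0 such that, for fixed ε ∈ (0,1/2) and large n, μ(G) can be estimated within 5εn with probability 2/3 using at most
$$2n^{2-c\varepsilon}+n^{3/2}(12T/\varepsilon)^{C/\varepsilon}$$
pair queries. No bound on running time is claimed.

*Proof.* We use Theorem 1.1(b) of Cohen and Roghani [CR26]. In a bipartite graph with n′ vertices and maximum degree at most d, where d ≥ 2, it estimates the matching size within εn′ with probability 0.9 using $(2d)^{O(1/\varepsilon)}$ list queries. The way T bounds the two greedy procedures below follows [BG24].

Put $\Delta=n^{c\varepsilon}$. Query each left–right pair independently with probability 1/Δ, and let F be the set of edges found. A *rectangle* is a product of a left vertex set and a right vertex set. With high probability at most 2n²/Δ pairs are sampled; we give up otherwise. Except with probability $4^ne^{-2n}$, every rectangle disjoint from F contains at most 2nΔ edges of G.

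Without further queries, build two sets H and U, both initially empty.

- While some rectangle disjoint from H contains a matching of ⌈εn⌉ edges of F, add that matching to H.
- While some rectangle disjoint from F contains a matching of ⌈εn⌉ pairs outside U, add the whole rectangle to U. These pairs need not be edges of G.

The matchings of the first loop in reverse order, and those of the second loop in forward order, satisfy the condition defining T. So each loop runs at most T times, and G′ = H ∪ (G ∩ U) has at most 3TΔn edges. A pair query to G′ costs at most one query to G.

We claim that μ(G) ≤ μ(G′) + 2εn. The vertices outside a minimum vertex cover of G′ span a rectangle disjoint from G′, and in particular from H. By König's theorem and the first stopping rule, removing at most εn vertices makes it disjoint from F. By the second stopping rule, removing at most εn more puts it inside U. It then contains no edge of G, which proves the claim.

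Delete all edges at vertices whose degree in G′ exceeds d = 6TΔ/ε. There are at most εn such vertices. An adjacency list of the remaining graph can be computed with (d+1)n pair queries. Running the estimator of [CR26] on this graph therefore costs $n(2d)^{C/\varepsilon}$ pair queries, for a suitable C. The total error is at most 5εn. Taking c = 1/(2C) gives the stated bound. ∎

Suppose that $T(n,\varepsilon)=n^{o(1)}$ for every fixed ε. Then, for small fixed δ, the largest ε that forces $n^{2-\delta}$ queries lies between $\delta^{4\log(1/\delta)}$ and O(δ). The lower end is unconditional. Whether it can be raised to a polynomial in δ remains open.
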